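\documentclass{amsart}
\usepackage{amsmath,amssymb,amscd}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\Rs}{\tilde{X}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title[Normal surface singularities as quotients]{Normal surface singularities as quotients, and their McKay correspondence}
\author{Claude}
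\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the complete local ring of any complex normal surface singularity is the ring of invariants of a pro-reductive group $G$, acting on a normal domain with a fixed point whose ideal is generated by a regular sequence of length two. The reflexive modules are the modules of covariants, and the Auslander--Reiten quiver is the McKay quiver of $G$. The limits of free orbits are parametrized by a regular surface $Y$, which is a resolution of the singularity, of infinite type when the singularity is not rational. On $Y$ we prove the multiplication formula of Esnault and Kn\"orrer and the theorem of Ito and Nakamura. For a Gorenstein singularity $Y$ is crepant, its dual graph is a union of connected components of the McKay graph deprived of the trivial representation, and its compactly supported derived category embeds in the equivariant one.
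\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be a finite subgroup of $\mathrm{SL}(V)$, with $\dim V=2$. McKay~\cite{McK} observed that the graph recording the decomposition of the products $V\otimes W$, for $W$ irreducible and non-trivial, is the dual graph of the minimal resolution of the quotient singularity. Gonzalez-Sprinberg and Verdier~\cite{GV} and Artin and Verdier~\cite{AV} matched the vertices by means of Chern classes of tautological bundles. Esnault and Kn\"orrer~\cite{EK} matched the edges by a multiplication formula for these classes. Auslander~\cite{Au} recognized the McKay quiver as the Auslander--Reiten quiver of the category of reflexive modules. Ito and Nakamura~\cite{IN} obtained the resolution as the space of limits of free orbits, and Kapranov and Vasserot~\cite{KV} turned the correspondence into an equivalence of derived categories (see also~\cite{BKR}). Finite subgroups of $\mathrm{GL}(V)$ were treated by Esnault~\cite{Es}, Wunram~\cite{Wu} and Ishii~\cite{Is}.

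One part of this theory, the matching of vertices, is known beyond quotient singularities. Wunram~\cite{Wu} proved that on a rational singularity the exceptional curves correspond to the \emph{special} indecomposable reflexive modules. Fern\'andez de Bobadilla and Romano-Vel\'azquez~\cite{FR}, building on Kahn's full sheaves~\cite{Ka}, proved that on a Gorenstein singularity the special indecomposable modules correspond to the divisors along which the Gorenstein form has order zero. They leave aside the edges and the structure of the category. In their setting there is no group, and no single resolution contains all the relevant divisors.

In this paper we supply both the group and the resolution, for an arbitrary normal surface singularity. We obtain:
\begin{itemize}
\item a presentation of the singularity as a quotient, for which the Auslander--Reiten quiver is the McKay quiver of a two-dimensional representation;
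\item one regular surface $Y$ on which all reflexive modules become globally generated vector bundles, and which parametrizes the limits of free orbits;
\item the multiplication formula and the theorem of Ito and Nakamura on $Y$;
\item in the Gorenstein case, the correspondence at the level of edges and of derived categories.
\end{itemize}

The group comes from the work of O'Sullivan~\cite{OS}, which is closely related to that of Andr\'e and Kahn~\cite{AK}. He attaches a universal pro-reductive group to a scheme whose ring of global functions is henselian local, and we apply this to the punctured spectrum. The two-dimensional representation is Auslander's fundamental module~\cite{Au}, studied by Yoshino and Kawamoto~\cite{YK}. Sections~\ref{sec:group} and~\ref{sec:natural} combine these results, and we include proofs. The main new step is geometric: we restrict almost split sequences to arcs, and compute the result using the Cohen--Macaulay approximation~\cite{AB} of the arc. The idea of attaching a reflexive module to an arc goes back to~\cite{AV} and is central in~\cite{FR}.

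The next section contains the precise statements.

\section{Description of results}

\subsection{Setting and notation}
Let $(R,\mm)$ be a complete normal local $\CC$-algebra of dimension two, with residue field $\CC$, which is not regular. We put $X=\Spec R$, denote the closed point by $x$ and set $U=X\setminus\{x\}$. The elements of the canonical module $\omega_R=H^0(U,\omega_U)$ are called \emph{forms}.

Finitely generated reflexive $R$-modules are the same as maximal Cohen--Macaulay modules, and the same as vector bundles on $U$. They satisfy the Krull--Schmidt theorem, and $[M:Q]$ denotes the multiplicity of an indecomposable $Q$ in $M$. We write
$$M\cdot N=(M\otimes N)^{\vee\vee},\qquad \tau M=\omega_R\cdot M.$$
We refer to~\cite{Yo} for almost split sequences. For a resolution $\Rs\to X$ we use freely the vanishing $H^1(\Rs,\omega_{\Rs})=0$ (see~\cite{Li}).

A \emph{pro-reductive group} is an affine group scheme over $\CC$ whose quotients of finite type are reductive, possibly disconnected. Representations are finite dimensional.

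\subsection{Surface singularities as quotients}
The first theorem is proved in Sections~\ref{sec:group} and~\ref{sec:natural}.

\begin{theorem}\label{th:A}
There are a pro-reductive group $G$, a normal domain $A$ with an action of $G$, and a two-dimensional subrepresentation $V\subset A$ with the following properties.
\begin{enumerate}
\item We have $A^G=R$, and $\Spec A\to X$ is a principal $G$-bundle over $U$.
\item The assignment $W\mapsto M_W:=(A\otimes W)^G$ is a bijection between isomorphism classes of representations of $G$ and of reflexive $R$-modules. It preserves sums, duals and tensor products, and takes dimension to rank.
\item Let $\nn=VA$. Then $A/\nn=\CC$, and the Koszul complex
$$0\to A\otimes\det V\to A\otimes V\to A\to\CC\to 0$$
is exact. Moreover $M_{\det V}\cong\omega_R$, and the Auslander--Reiten quiver of $R$ is the McKay quiver of $(G,V)$.
\item If $X$ is a quotient singularity, then $G$ is finite and $A$ is a power series ring. Otherwise the image of $G$ in $\mathrm{GL}(V)$ contains $\mathrm{SL}(V)$, and $A$ is not noetherian.
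\end{enumerate}
\end{theorem}

\subsection{The resolution and the multiplication formula}
In Section~\ref{sec:Y} we construct a regular two-dimensional scheme $\pi:Y\to X$, locally of finite type and isomorphic to $X$ over $U$, to which every arc lifts. It is obtained by blowing up the poles of the forms indefinitely, and discarding them. Its exceptional curves are smooth and rational, with self-intersection at most $-2$. They are the prime divisors over $x$ along which the smallest order of a form is zero. If $X$ is rational, $Y$ is the minimal resolution. Otherwise it has infinitely many exceptional curves.

The following theorem is proved in Section~\ref{sec:taut}.

\begin{theorem}\label{th:B}
For every representation $W$ the sheaf $\TT_W=\pi^*M_W/\mathrm{torsion}$ is locally free on $Y$. There is an injection $E\mapsto W_E$ from the exceptional curves of $Y$ to the non-trivial irreducible representations of $G$ such that:
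\begin{enumerate}
\item $c_1(\TT_{W_E})\cdot E'=\delta_{EE'}$ for all exceptional curves $E,E'$;
\item for every non-trivial irreducible $W$ we have, in $\mathrm{Pic}(Y)$,
$$c_1(\TT_{V\otimes W})-c_1(\TT_W)-c_1(\TT_{\det V\otimes W})=
\begin{cases}[E]&\text{if }W=W_E,\\ 0&\text{if $W$ is none of the }W_E.\end{cases}$$
\end{enumerate}
\end{theorem}

We call the $W_E$ \emph{special}. For rational and for Gorenstein singularities they give the special modules of~\cite{Wu} and~\cite{FR} (Remark~\ref{rem:special}).

\subsection{The edges}
Suppose that $X$ is Gorenstein. Then $V$ is self-dual, so the McKay quiver is a graph. The Gorenstein form trivializes $\omega_Y$, so all the exceptional curves are $(-2)$-curves. In Section~\ref{sec:edges} we prove:

\begin{theorem}\label{th:C}
Let $X$ be Gorenstein.
\begin{enumerate}
\item For every representation $W$, the number $c_1(\TT_W)\cdot E$ is the multiplicity of $W_E$ in $W$.
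\item Remove the trivial representation from the McKay graph. Then $E\mapsto W_E$ is an isomorphism from the dual graph of $Y$ onto a union of connected components of the remaining graph.
\item If $X$ is not rational, all these components are of type $A_\infty$.
\end{enumerate}
\end{theorem}

\subsection{Clusters and derived categories}
A \emph{$G$-cluster} is a $G$-stable ideal $I\subset A$ such that $A/I$ is the regular representation. An \emph{arc} is a morphism $\Spec\CC[[t]]\to X$ taking the closed point to $x$ and the generic point into $U$. Over the generic point of an arc lies a free orbit. Its \emph{limit} is the special fibre of $(A\otimes_R\CC[[t]])/\mathrm{torsion}$.

Let $D^b_G(A)$ be the bounded derived category of finitely presented equivariant $A$-modules. The last theorem is proved in Section~\ref{sec:derived}.

\begin{theorem}\label{th:D}
\begin{enumerate}
\item The limits of free orbits are finitely generated $G$-clusters. They are the fibres $I_y$ of a flat family over $Y$, and distinct closed points $y\in Y$ give distinct clusters.
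\item The non-trivial irreducible constituents of $I_y/\nn I_y$ are the duals of the $W_E$ with $y\in E$, each with multiplicity one.
\item There is a fully faithful exact functor $\Psi$ from the category of bounded coherent complexes on $Y$ with finite length cohomology to $D^b_G(A)$. If $X$ is Gorenstein, $\Psi$ extends to a fully faithful functor on the complexes supported on finitely many exceptional curves, and
$$\Psi(\OO_E(-1)[1])=(A/\nn)\otimes W_E.$$
\end{enumerate}
\end{theorem}

Three limitations should be noted. Theorem~\ref{th:A} does not list the reflexive modules, which is in general a wild problem. We describe the clusters that are limits of free orbits, and do not claim that there are no others. Finally, the derived embedding along exceptional curves is proved only in the Gorenstein case.

\section{The group of a surface singularity}\label{sec:group}

\begin{lemma}\label{lem:trace}
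An endomorphism $e$ of an indecomposable reflexive module is invertible if and only if $\tr(e)\notin\mm$. For any reflexive modules $M$ and $N$ we have
$$[M^\vee\cdot N:R]=\sum_Q[M:Q][N:Q],$$
where $Q$ runs over the indecomposable reflexive modules.
\end{lemma}

\begin{proof}
Let $r$ be the rank. The characteristic polynomial of $e$ has coefficients in $R$. By Hensel's lemma and indecomposability its reduction modulo $\mm$ is $(T-\lambda)^r$ for some $\lambda\in\CC$. Hence $\det e$ is a unit if and only if $\tr(e)\equiv r\lambda$ is.

It follows that the right hand side of the formula is the rank of the pairing
$$\Hom(M,N)\times\Hom(N,M)\to\CC,\qquad (g,h)\mapsto\tr(gh)\bmod\mm.$$
The trace identifies $\Hom(N,M)$ with the dual of $\Hom(M,N)=M^\vee\cdot N$. So this rank is also the number of free summands of $M^\vee\cdot N$.
\end{proof}

Let $G_0=\prod_Q\mathrm{GL}(\operatorname{rank}Q)$, and let $P_0\to U$ be the product of the frame bundles of all the indecomposable $Q$. A \emph{reduction} is a pair $(G,P)$, where $G\subset G_0$ is a closed pro-reductive subgroup and $P\subset P_0$ is a closed principal $G$-subbundle.

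The intersection of a chain of reductions $(G_i,P_i)$ is a reduction. Indeed, in a finite type quotient of $G_0$ the images of the $G_i$ stabilize at the image of $\bigcap G_i$, so this group is pro-reductive. Also $\bigcap P_i$ is faithfully flat over $U$, since a filtered colimit of faithfully flat algebras is faithfully flat. By Zorn's lemma there is a minimal reduction $(G,P)$, which we fix. Minimality has the following consequence.
\begin{itemize}
\item[$(*)$] Let $H$ be a finite type quotient of $G$ and $L\subset H$ a reductive subgroup. If there is an equivariant morphism $P\to H/L$, then $L=H$.
\end{itemize}
In fact the preimage of the base point is a reduction to the preimage of $L$ in $G$.

Put $A=H^0(P,\OO_P)$. Then $A^G=R$ and $P=\Spec A\times_XU$. The module $M_W=(A\otimes W)^G$ consists of the sections of the vector bundle on $U$ associated with $P$ and $W$. Therefore it is reflexive of rank $\dim W$, and
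$$M_{W\otimes W'}=M_W\cdot M_{W'},\qquad M_{W^*}=M_W^\vee,\qquad A=\bigoplus_{W\text{ irreducible}}M_W\otimes W^*.$$

The ring $A$ is the union of the rings of functions of the bundles $P_H$ induced by the finite type quotients $H$ of $G$. Each $P_H$ is regular. It is connected by $(*)$, applied to the stabilizer of a connected component. So $A$ is a normal domain.

The next statement is O'Sullivan's theorem~\cite{OS} for the scheme $U$.

\begin{proposition}\label{prop:OS}
The assignment $W\mapsto M_W$ is a bijection between irreducible representations of $G$ and indecomposable reflexive modules, up to isomorphism.
\end{proposition}

\begin{proof}
We claim that $M_W$ has no free summand if $W$ is irreducible and non-trivial. Otherwise there are elements of $M_W$ and $M_{W^*}$ whose pairing is $1$. They define an equivariant morphism
$$P\to T=\{(w,w')\in W\oplus W^*:\langle w,w'\rangle=1\}.$$
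Let $H$ be the image of $G$ in $\mathrm{GL}(W)$. Taking invariants gives a morphism $X\to T/\!\!/H$. Let $z$ be the image of $x$, and $H/L$ the closed orbit over $z$. The group $L$ is reductive, and $L\ne H$ because $T$ has no fixed point.

By Luna's slice theorem~\cite{Lu}, $z$ has an \'etale neighbourhood $T'\to T/\!\!/H$ such that $T\times_{T/\!\!/H}T'$ maps equivariantly to $H/L$. Since $R$ is strictly henselian, $X\to T/\!\!/H$ lifts to $T'$. We get an equivariant morphism $P\to H/L$, contradicting $(*)$.

By the claim, $[M_W^\vee\cdot M_{W'}:R]=\dim\Hom_G(W,W')$ for all $W,W'$. Lemma~\ref{lem:trace} now shows that the $M_W$, for $W$ irreducible, are indecomposable and pairwise non-isomorphic. Every indecomposable module comes from a representation of $G_0$, and hence of $G$.
\end{proof}

This proves parts (1) and (2) of Theorem~\ref{th:A}.

\section{The natural representation}\label{sec:natural}

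\subsection{The Koszul complex}
Let $\eta$ generate the socle of $H^1(U,\omega_U)=H^2_\mm(\omega_R)$. It defines an extension on $U$ of $\OO_U$ by $\omega_U$. The sections of the middle term form the \emph{fundamental module} $F$, of rank two. We define $V$ by $F\cong M_V$. Then $\omega_R\cong M_{\det V}$, and the map $F\to R$ is an element of $(A\otimes V^*)^G$, that is, an equivariant map $V\to A$.

Tensoring the extension with a reflexive module $M$ and taking sections over $U$ gives an exact sequence
\begin{equation}\label{eq:AR}
0\to\tau M\to F\cdot M\to M.
\end{equation}

\begin{lemma}[Auslander~\cite{Au}]\label{lem:AR}
Let $M$ be indecomposable. A map of reflexive modules $g:N\to M$ lifts to $F\cdot M$ if and only if it is not a split epimorphism. In particular, if $M\not\cong R$ the last map of \eqref{eq:AR} is surjective and the sequence is almost split.
\end{lemma}

\begin{proof}
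The obstruction to lifting is $g\otimes\eta\in H^1(U,N^\vee\otimes M\otimes\omega_U)$. By local duality it vanishes if and only if its pairing $\tr(gh)\eta$ with every $h:M\to N$ vanishes. By Lemma~\ref{lem:trace} this means that no $gh$ is invertible. The last assertion follows because $\tau M$ is indecomposable.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:A}, (3)]
The sequence \eqref{eq:AR} for $M_W$ is obtained by applying $(-\otimes W)^G$ to the Koszul complex $A\otimes\det V\to A\otimes V\to A$. Let $W$ be irreducible. By Lemma~\ref{lem:AR} with $N=R$, the cokernel of the last map of \eqref{eq:AR} is $\CC$ if $W$ is trivial, and zero otherwise. So the Koszul complex resolves $A/\nn=\CC$. In particular $V\to A$ is injective.

The map $M_{V\otimes W}\to M_W$ is right almost split. It is minimal, because its kernel is indecomposable and the sequence does not split over $U$. Hence the number of arrows from $M_{W'}$ to $M_W$ in the Auslander--Reiten quiver is the multiplicity of $W'$ in $V\otimes W$.
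\end{proof}

Note that every proper $G$-stable ideal of $A$ is contained in $\nn$. Otherwise it would surject onto $A/\nn$, and so contain an invariant outside $\mm$.

\subsection{The image of the group}
The dichotomy below can also be deduced from the theorem of~\cite{YK} that $F$ decomposes only for cyclic quotient singularities. We give a direct argument.

\begin{proof}[Proof of Theorem~\ref{th:A}, (4)]
Let $\Gamma\subset\mathrm{GL}(V)$ be the image of $G$. Its identity component either contains $\mathrm{SL}(V)$ or is a torus.

In the first case there are infinitely many indecomposable reflexive modules, so $X$ is not a quotient singularity~\cite{He}. For $k>0$ the representation $\nn^k/\nn^{k+1}$ is a quotient of $\Sym^kV$, and has no invariants. Thus $\mm\subset\bigcap_k\nn^k$, and the domain $A$ is not noetherian by Krull's theorem.

Suppose that the identity component is a torus $T$, and let $G'\subset G$ be its preimage. The ring $R'=A^{G'}$ is a normal domain finite over $R$. So it is complete and local of dimension two, with maximal ideal $\mm'=\nn\cap R'$. For a character $\chi$ of $T$ let $A_\chi$ be the corresponding eigenspace of $G'$. It is a reflexive $R'$-module of rank one, and $A_\chi\otimes A_{\chi'}\to A_{\chi+\chi'}$ is an isomorphism at the primes of height one.

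Choose a basis $u,v$ of $V$ formed by eigenvectors of $T$, with weights $\alpha,\beta$. From $A=\CC\oplus(u,v)A$ we obtain, for every $N\ge1$,
\begin{equation}\label{eq:monomials}
\mm'=\bigl\langle\, u^iv^j:\ 0<i+j<N,\ i\alpha+j\beta=0\,\bigr\rangle_\CC+\sum_{i+j=N}u^iv^jA_{-i\alpha-j\beta}.
\end{equation}
The ideals $uA_{-\alpha}$ and $vA_{-\beta}$ of $R'$ are non-zero, proper and reflexive. Hence they lie in primes $\mathfrak p$ and $\mathfrak q$ of height one, and
$$u^iv^jA_{-i\alpha-j\beta}\subset\mathfrak p^{(i)}\cap\mathfrak q^{(j)}.$$
By Chevalley's lemma, high symbolic powers of $\mathfrak p$ and $\mathfrak q$ lie in $\mm'^2$. Taking $N$ large in \eqref{eq:monomials}, we see that $\mm'$ is generated by $T$-invariant monomials. If $T$ were non-trivial these would all be powers of a single monomial, which is impossible since $\dim R'=2$. So $T$ is trivial and $R'=\CC[[u,v]]$.

If $G'$ had a non-trivial irreducible representation, its isotypic component $B\subset A$ would be a non-zero finite $R'$-module with $B=(u,v)B$. This contradicts Nakayama's lemma. Hence $G'$ is trivial, $G$ is finite and $A=\CC[[u,v]]$.
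\end{proof}

\begin{corollary}\label{cor:shape}
If $X$ is not a quotient singularity, $G$ has a normal subgroup $S$ mapping isomorphically onto $\mathrm{SL}(V)$. The irreducible representations of $G$ are the $\Sym^kV\otimes W$, with $k\geq0$ and $W$ an irreducible representation of $G/S$, and these are pairwise distinct. If $X$ is moreover Gorenstein, the components of the McKay graph are the half-lines
$$W,\quad V\otimes W,\quad \Sym^2V\otimes W,\quad\dots$$
\end{corollary}

\begin{proof}
In each finite type quotient of $G$ dominating $\Gamma$, exactly one simple factor of the identity component maps onto $\mathrm{SL}(V)$. It does so isomorphically, as $\mathrm{SL}(V)$ is simply connected. Let $S$ be the limit of these factors. Every automorphism of $S$ is inner. So an irreducible representation $W'$ of $G$ is isotypic under $S$, and equals $\Sym^kV\otimes\Hom_S(\Sym^kV,W')$ for a unique $k$. This gives the classification. The last assertion is the Clebsch--Gordan formula.
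\end{proof}

\section{Small resolutions and the surface $Y$}\label{sec:Y}

Let $\Rs\to X$ be a resolution, and write $\omega=\omega_{\Rs}$. We denote by $\WW$ the sheaf of rational $2$-forms generated by $\omega_R$. For an effective exceptional cycle $B$, the vanishing of $H^1(\omega)$ gives
\begin{equation}\label{eq:residue}
H^0(\omega(B))/H^0(\omega)=H^0(\omega_B)=H^1(\OO_B)^*.
\end{equation}

\begin{definition}
The resolution is \emph{small} if $\WW=\omega(D)$ for an exceptional cycle $D\geq0$. In that case we put $\Rs^\circ=\Rs\setminus\operatorname{Supp}D$.
\end{definition}

For Gorenstein singularities this is the notion of~\cite{FR}, and the minimal resolution is small. In general the existence of small resolutions needs a proof. The first step uses Serre duality as in~\cite{CFHR}.

\begin{lemma}\label{lem:pole}
If some form is not regular at a closed point $y\in\Rs$, then some form generates $\omega(B)$ at $y$, for an effective exceptional cycle $B$.
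\end{lemma}

\begin{proof}
Among the polar divisors of forms, choose $B$ minimal with $y\in B$. Let $T\neq0$ be the image of $H^0(\omega_B)$ in the stalk $\omega_{B,y}$. By \eqref{eq:residue}, a non-zero element of $T$ comes from a form whose polar divisor is at most $B$ and contains $y$, so equals $B$. Such an element therefore generates a submodule of finite colength of $\omega_{B,y}$.

Suppose that no element of $T$ generates $\omega_{B,y}$. Then $H^0(\mm_y\omega_B)=H^0(\omega_B)$, so $H^1(\mm_y\omega_B)\to H^1(\omega_B)$ is not injective. By Serre duality there is a map $\varphi:\mm_y\omega_B\to\omega_B$ that does not extend to $\omega_B$.

The map $\varphi$ induces an endomorphism of the finite dimensional space $T$. Let $\lambda$ be an eigenvalue. At $y$ the map $\varphi-\lambda$ kills a submodule of finite colength. As $\omega_{B,y}$ has depth one, $\varphi=\lambda$ near $y$. So $\varphi$ extends, a contradiction.
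\end{proof}

\begin{proposition}\label{prop:small}
The minimal resolution $\Rs_0$ of the blow-up of the fractional ideal $\omega_R$ is small.
\end{proposition}

\begin{proof}
On $\Rs_0$ the sheaf $\WW$ is invertible. Write $\WW=\omega(D_+-D_-)$, with $D_\pm$ effective and without common components. By Lemma~\ref{lem:pole} their supports are disjoint. We must show that $D_-=0$.

Every form lies in $H^0(\omega(D_+))$. By \eqref{eq:residue} and the theorem on formal functions, $H^1(\OO)\to H^1(\OO_{D_+})$ is bijective. The divisor $Z$ of a general section of $\WW$ contains no exceptional curve, so it is affine. In the diagram with exact rows
$$\begin{CD}
H^0(\WW|_Z)@>>>H^1(\OO)@>>>H^1(\WW)@>>>0\\
@VVV@VVV@VVV\\
H^0(\WW|_{Z\cap D_+})@>>>H^1(\OO_{D_+})@>>>H^1(\WW|_{D_+})@>>>0
\end{CD}$$
the first vertical map is thus surjective, and the third is bijective. The third map factors through $H^1(\omega(D_+))$, because $\WW=\omega(D_+)$ near $D_+$. So $H^1(\WW)\to H^1(\omega(D_+))$ is injective. Both sheaves have global sections $\omega_R$. Hence their quotient $\omega|_{D_-}$ has no non-zero section.

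If $E\le D_-$ were a $(-1)$-curve, then $\WW\cdot E\geq1$ by minimality of $\Rs_0$. The subsheaf $\WW(E)/\WW$ of $\omega|_{D_-}$ would then have a non-zero section. So there is no such curve, and $K\cdot D_-\geq0$ for the canonical class $K$. Therefore
$$0\geq\chi(\omega|_{D_-})=\tfrac12\,(K\cdot D_--D_-^2)\geq-\tfrac12\,D_-^2,$$
and $D_-=0$ by negative definiteness.
\end{proof}

Every small resolution dominates $\Rs_0$. Under the blow-up $\sigma$ of a point, with exceptional curve $E_\sigma$, the cycle $D$ becomes $\sigma^*D-E_\sigma$. So the small resolutions are those obtained from $\Rs_0$ by successively blowing up points of $D$. Any two of them are dominated by a third, namely the smallest resolution on which the curves of both appear. A morphism $\Rs'\to\Rs$ of small resolutions is an isomorphism over $\Rs^\circ$, and gives an open immersion $\Rs^\circ\subset\Rs'^\circ$.

\begin{definition}
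The surface $\pi:Y\to X$ is the union of the $\Rs^\circ$ over all small resolutions.
\end{definition}

It is regular, $\omega_R$ generates $\omega_Y$, and $Y$ maps to every small resolution. In the Gorenstein case these blow-ups are the usual ones on the anticanonical curve of a Poisson surface (see~\cite{Ra}).

\begin{proposition}\label{prop:Y}
\begin{enumerate}
\item Every arc lifts uniquely to $Y$.
\item Every exceptional curve $E$ of $Y$ is contained in some $\Rs^\circ$. It is isomorphic to $\mathbb P^1$, and $E^2\le-2$, with equality if $X$ is Gorenstein.
\item If $X$ is rational, $Y$ is the minimal resolution. Otherwise $Y$ has infinitely many exceptional curves.
\end{enumerate}
\end{proposition}

\begin{proof}
Consider on a small resolution an arc, or an exceptional curve not contained in $D$. Blowing up a point where it meets $D$ lowers its intersection number with $D$. After finitely many steps it lies in $\Rs^\circ$. This proves (1) and the first assertion of (2).

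No form has a pole along $E$, so $H^1(\OO_E)=0$ by \eqref{eq:residue}, and $E\cong\mathbb P^1$. Moreover $K\cdot E=\WW\cdot E\geq0$, with equality if $\omega_R$ is free. This proves (2).

By \eqref{eq:residue}, $X$ is rational if and only if $D=0$. In that case $Y=\Rs_0$, which has no $(-1)$-curve by (2). If $D\neq0$, blowing up a general point of a component of coefficient $d$ creates a curve of coefficient $d-1$. So over each such point there is a curve of $Y$.
\end{proof}

\section{Tautological bundles and the multiplication formula}\label{sec:taut}

For a reflexive module $M$ put $\TT(M)=\pi^*M/\mathrm{torsion}$, so that $\TT_W=\TT(M_W)$.

\subsection{The modules of a curvette}
By a \emph{curvette} we mean a regular irreducible curve $C$, closed in a small resolution $\Rs$, contained in $\Rs^\circ$ and not exceptional. Since $R$ is complete, $C$ is the spectrum of a ring $\OO_C\cong\CC[[t]]$ finite over $R$. Curvettes pass through every closed point of $Y$, in every direction. As $\OO_C$ has no sections supported at the closed point,
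\begin{equation}\label{eq:adj}
\Hom_Y(\TT(M),\OO_C)=\Hom_R(M,\OO_C).
\end{equation}

\begin{lemma}\label{lem:curvette}
For a curvette $C\subset\Rs^\circ$ there is an exact sequence
\begin{equation}\label{eq:NC}
0\to\WW^a\to\mathcal N_C\to\OO_C\to0
\end{equation}
on $\Rs$ with the following properties.
\begin{enumerate}
\item The sheaf $\mathcal N_C$ is locally free and globally generated, and $N_C=H^0(\mathcal N_C)$ is reflexive.
\item For every reflexive $M$ the sequence
$$0\to\Hom(M,\omega_R^a)\to\Hom(M,N_C)\to\Hom(M,\OO_C)\to0$$
is exact.
\item The bundle $\mathcal N_C\otimes\WW^{-1}$ is globally generated, and its determinant is $\OO(C)$. Its module of sections $M_C$ is reflexive, and $\tau M_C=N_C$.
\end{enumerate}
\end{lemma}

\begin{proof}
Grothendieck duality gives an isomorphism
$$\Ext^1_{\Rs}(\OO_C,\omega)\cong\Ext^1_R(\OO_C,\omega_R).$$
It takes an extension to the push-out of its sequence of global sections along $H^0(\omega)\subset\omega_R$. Choose generators $\xi_1,\dots,\xi_a$ of this $R$-module. They define an extension of $\OO_C$ by $\omega^a$, and we let \eqref{eq:NC} be its push-out along $\omega\subset\WW$. The global sections of \eqref{eq:NC} form the extension
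$$0\to\omega_R^a\to N_C\to\OO_C\to0$$
defined by the $\xi_i$. In particular $\mathcal N_C$ is globally generated.

Since the $\xi_i$ generate, $\Ext^i_R(N_C,\omega_R)=0$ for $i>0$, so $N_C$ is reflexive. Near $C$ we have $\WW=\omega$, and the $\xi_i$ generate the sheaf $\mathcal Ext^1(\OO_C,\omega)$. The same argument then shows that $\mathcal N_C$ is locally free. This proves (1). Part (2) holds because $\Ext^1_R(M,\omega_R)=0$.

We have $M_C=\Hom(\WW,\mathcal N_C)=\Hom(\omega_R,N_C)$, which is reflexive with $\tau M_C=N_C$. Twisting \eqref{eq:NC} by $\WW^{-1}$ gives an extension of $\OO_C$ by $\OO^a$. It is exact on global sections, by (2) for $M=\omega_R$. This proves (3).
\end{proof}

\begin{proposition}\label{prop:locfree}
For every reflexive $M$ the sheaf $\TT(M)$ is locally free.
\end{proposition}

\begin{proof}
Let $y\in\Rs^\circ$ be a closed point and $C$ a curvette through it. Let $\mathcal E$ be the double dual of the pullback of $M$ to $\Rs$. It is locally free, and it suffices to show that $M$ generates it at $y$.

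If not, there is a surjection $\psi:\mathcal E\to\OO_C$ with $\psi(M)\subset t\OO_C$. By Lemma~\ref{lem:curvette}, the map $t^{-1}\psi:M\to\OO_C$ lifts to $N_C$. The lift induces a map $\mathcal E\to\mathcal N_C$, since $\mathcal N_C$ is locally free. The composite $\psi':\mathcal E\to\OO_C$ satisfies $t\psi'=\psi$ at the generic point of $C$, and hence everywhere. So $\psi$ is not surjective, a contradiction.
\end{proof}

\subsection{The divisor of an almost split sequence}
Let $M\not\cong R$ be indecomposable. The almost split sequence \eqref{eq:AR} gives a complex of vector bundles
$$\TT(\tau M)\to\TT(F\cdot M)\to\TT(M),$$
whose second map is surjective. Let $\mathcal K$ be the kernel of that map. The induced map $\alpha_M:\TT(\tau M)\to\mathcal K$ is an isomorphism over $U$. We define
$$\Delta_M=\operatorname{div}(\det\alpha_M).$$
This is an effective, locally finite sum of exceptional curves, and
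\begin{equation}\label{eq:Delta}
[\Delta_M]=c_1(\TT(F\cdot M))-c_1(\TT(M))-c_1(\TT(\tau M)).
\end{equation}

\begin{proposition}\label{prop:key}
For every curvette $C$ we have $C\cdot\Delta_M=[M_C:M]$.
\end{proposition}

\begin{proof}
The intersection number is the length of the cokernel of the transpose of $\alpha_M|_C$. Since $\mathcal K$ is a subbundle of $\TT(F\cdot M)$, by \eqref{eq:adj} this cokernel is
$$\coker\bigl(\Hom(F\cdot M,\OO_C)\to\Hom(\tau M,\OO_C)\bigr).$$
The map $\Hom(F\cdot M,\omega_R)\to\Hom(\tau M,\omega_R)$ is surjective, because $\Ext^1(M,\omega_R)=0$. By Lemma~\ref{lem:curvette}, (2), the cokernel is therefore unchanged if we replace $\OO_C$ by $N_C$.

The sequence is almost split, so a map from $\tau M$ to an indecomposable module extends to $F\cdot M$ exactly when it is not an isomorphism. Hence the cokernel has dimension $[N_C:\tau M]=[M_C:M]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:B}]
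Let $E\subset\Rs^\circ$ be an exceptional curve of $Y$. Choose a curvette $C$ transverse to $E$ at a point lying on no other exceptional curve.

The decomposition of $M_C$ into indecomposables decomposes $\mathcal N_C\otimes\WW^{-1}$ into globally generated bundles. These have non-negative degrees on the exceptional curves of $\Rs$. The degrees add up to $1$ on $E$, and to $0$ on the other curves. So one summand has degree $1$ on $E$ and $0$ elsewhere. Call its module $M_E$, and define $W_E$ by $M_E\cong M_{W_E}$.

The other summands have degree zero on all exceptional curves, and we claim that they are trivial. Choose sections forming a basis at one closed point. On each exceptional curve their determinant vanishes either identically or nowhere. The exceptional set is connected, so the determinant vanishes nowhere. Thus
\begin{equation}\label{eq:MC}
M_C\cong M_E\oplus R^c.
\end{equation}

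The bundle $\TT(M_E)$ is the pullback to $Y$ of the distinguished summand. A curve of $Y$ either appears on $\Rs$ or is contracted there. This proves (1), and shows that the $M_E$ are non-free and pairwise non-isomorphic.

Let $M\not\cong R$ be indecomposable. The coefficient of $E$ in $\Delta_M$ is $C\cdot\Delta_M$. By Proposition~\ref{prop:key} and \eqref{eq:MC}, it is $1$ if $M\cong M_E$ and $0$ otherwise. In particular $M_E$ does not depend on $C$. Letting $E$ vary we obtain
\begin{equation}\label{eq:DeltaE}
\Delta_{M_E}=E,\qquad \Delta_M=0\ \text{ if $M$ is none of the }M_E.
\end{equation}
Together with \eqref{eq:Delta} this proves (2).
\end{proof}

\begin{remark}\label{rem:special}
We have $M_C^\vee=\Hom(N_C,\omega_R)$, which is the kernel of the surjection $R^a\to\Ext^1_R(\OO_C,\omega_R)\cong\OO_C$. So $M_E$ is the non-free part of the dual of the module of relations among generators of $\OO_C$. This is the construction of the special module attached to $E$ in~\cite{Wu} and in~\cite{FR}.
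\end{remark}

\section{The McKay graph of a Gorenstein singularity}\label{sec:edges}

In this section $X$ is Gorenstein. Thus $\tau M=M$, $N_C=M_C$, and $E^2=-2$ for every exceptional curve of $Y$. By Theorem~\ref{th:B} the globally generated bundle $\TT(F\cdot M_E)$ has degree $2+E^2=0$ on $E\cong\mathbb P^1$. So
\begin{equation}\label{eq:trivial}
\TT(F\cdot M_E)|_E\ \text{ is trivial.}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{th:C}]
For (1), it suffices to show that an indecomposable $Q$ with $c_1(\TT(Q))\cdot E>0$ is isomorphic to $M_E$. The bundle $\TT(Q)|_E$ has a summand $\OO_E(b)$ with $b>0$. Take $C$ as in \eqref{eq:MC}, and a map $\TT(Q)\to\OO_C$ which is non-zero on the fibre of $\OO_E(b)$ at $C\cap E$. By Lemma~\ref{lem:curvette} it lifts to a map $Q\to M_E\oplus R^c$.

There is no non-zero map from $\OO_E(b)$ to a trivial bundle. Hence the component $g:Q\to M_E$ is non-zero on $\OO_E(b)$, and by \eqref{eq:trivial} it does not factor through $F\cdot M_E$. By Lemma~\ref{lem:AR} it is a split epimorphism, so $Q\cong M_E$.

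Let $W$ be irreducible and non-trivial. By (1) and \eqref{eq:Delta},
$$[V\otimes W:W_E]=2\,[W:W_E]+\Delta_{M_W}\cdot E.$$
By \eqref{eq:DeltaE} this equals $E'\cdot E$ if $W=W_{E'}$ with $E'\neq E$. It vanishes if $W=W_E$ or if $W$ is not special. This proves (2).

Part (3) follows from Corollary~\ref{cor:shape}, since the trivial representation is the end of its half-line.
\end{proof}

\begin{example}
Let $X$ be the cone over a smooth plane cubic. On the minimal resolution $D$ is the cubic itself. Over each point $p\in D$ the surface $Y$ contains a chain $E_{p,1},E_{p,2},\dots$ of $(-2)$-curves, obtained by repeatedly blowing up $p$ on the strict transform of $D$. The line of the cone through $p$ lifts to a curvette transverse to $E_{p,1}$. By Remark~\ref{rem:special}, the representation attached to $E_{p,1}$ is the character $\chi_p$ given by the divisor class of this line. Theorem~\ref{th:C} then shows that $E_{p,k}$ corresponds to $\Sym^{k-1}V\otimes\chi_p$.
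\end{example}

\section{Derived categories and clusters}\label{sec:derived}

\subsection{The derived correspondence}
We return to an arbitrary $X$. The equivariant modules $A\otimes W$ are projective, and
$$\Hom^G_A(A\otimes W,A\otimes W')=\Hom_R(M_W,M_{W'}).$$
The kernel of a map of reflexive modules is reflexive. So the kernel of a map $A\otimes W\to A\otimes W'$ is again of the form $A\otimes W''$. Hence finitely presented equivariant modules form an abelian category of global dimension at most two, and $D^b_G(A)$ is the bounded homotopy category of reflexive $R$-modules. Applying $\TT$ term by term gives an exact functor
$$\Phi:D^b_G(A)\to D^b(Y).$$

Let $\mathcal D\subset D^b_G(A)$ be the full subcategory of the objects $L$ such that
$$\Hom(K,L[i])\to\Hom(\Phi K,\Phi L[i])$$
is bijective for all $K$ and $i$. It is enough to test this when $K$ is an indecomposable reflexive module $Q$. The category $\mathcal D$ is triangulated, and $\Phi$ is fully faithful on it. We let $\Psi$ be the inverse of $\Phi|_{\mathcal D}$, defined on its essential image.

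\begin{proof}[Proof of Theorem~\ref{th:D}, (3)]
For a curvette $C$ let $L_C=[\omega_R^a\to N_C]$, in degrees $-1,0$. By \eqref{eq:NC} we have $\Phi L_C=\OO_C$. By Lemma~\ref{lem:curvette} and \eqref{eq:adj}, both $\Hom(Q,L_C[i])$ and $\Ext^i_Y(\TT(Q),\OO_C)$ equal $\Hom_R(Q,\OO_C)$ for $i=0$, and vanish otherwise. So $L_C\in\mathcal D$.

The essential image therefore contains the cone $\OO_y$ of $t:\OO_C\to\OO_C$, for every closed point $y$. Hence it contains all complexes with finite length cohomology.

Now let $X$ be Gorenstein, and let $M=M_E$ have rank $r$. The complex
$$S_E=[M\to F\cdot M\to M],$$
in degrees $-2,-1,0$, is the Koszul resolution of $(A/\nn)\otimes W_E$. We have $\Phi S_E=\mathcal H[1]$, where $\mathcal H=\coker\alpha_M$. Since $\Delta_M=E$ is smooth and reduced, $\mathcal H$ is a line bundle on $E$. Consider the extension
\begin{equation}\label{eq:H}
0\to\mathcal H\to\TT(F\cdot M)/\TT(M)\to\TT(M)\to0.
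\end{equation}
Its restriction to $E$ is exact. By \eqref{eq:trivial}, the middle term restricts to the cokernel of a map $\OO_E(1)\oplus\OO_E^{r-1}\to\OO_E^{2r}$. Such a map kills $\OO_E(1)$ and is constant on the rest, so its cokernel is trivial. It follows that $\mathcal H=\OO_E(-1)$ and that \eqref{eq:H} does not split.

By Lemma~\ref{lem:AR}, $\Hom(Q,S_E[i])$ is $\CC$ if $Q\cong M$ and $i=0$, and vanishes otherwise. By Theorem~\ref{th:C}, (1), the same holds for
$$\Hom(\TT(Q),\mathcal H[i+1])=H^{i+1}(E,\TT(Q)^\vee\otimes\OO_E(-1)).$$
The generator of the first space goes to the class of \eqref{eq:H}, which is not zero. So $S_E\in\mathcal D$. The sheaves $\OO_E(-1)$ and $\OO_y$ generate all complexes supported on finitely many exceptional curves, and the proof is complete.
\end{proof}

\subsection{The clusters}

\begin{proof}[Proof of Theorem~\ref{th:D}, (1) and (2)]
By Proposition~\ref{prop:locfree} the sheaf of algebras
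$$\mathcal A=\pi^*A/\mathrm{torsion}=\bigoplus_W\TT_W\otimes W^*$$
is flat over $Y$. For a closed point $y$, let $I_y$ be the kernel of the surjection $A\to\mathcal A(y)$ onto the fibre. Since $\TT_W$ has rank $\dim W$, the ideal $I_y$ is a $G$-cluster.

By Proposition~\ref{prop:Y} an arc lifts to a morphism $\gamma$ into $Y$, and $(A\otimes_R\CC[[t]])/\mathrm{torsion}=\gamma^*\mathcal A$. Every closed point lies on a curvette. So the limits of free orbits are exactly the $I_y$.

The object $\Psi(\OO_y)$ is the module which represents the functor $Q\mapsto\TT(Q)(y)^*$ on reflexive modules. This functor depends only on $I_y$, because $\TT_W(y)=(A/I_y\otimes W)^G$. Since $\Psi$ is fully faithful, $I_y$ determines $y$.

To prove finite generation, take a curvette $C$ through $y$ and a surjection of $R$-modules $R^b\to\OO_C$. Its kernel is reflexive, say $M_{W_0}$. We get a complex
$$A\otimes W_0\to A^b\to\mathcal A|_C\to0,$$
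whose second map is surjective. After applying $(-\otimes W)^G$, the kernel of that map consists of the elements of $M_W^b$ whose image vanishes at the generic point of $C$. This kernel is $M_{W_0}\cdot M_W$, as one sees over $U$. So the complex is exact, and $\mathcal A|_C$ is finitely presented over $A$. The same then holds for the cokernel $A/I_y$ of its endomorphism $t$. Hence $I_y$ is finitely generated, and (1) is proved.

Since $I_y\subset\nn$, we have $I_y/\nn I_y=\mathrm{Tor}_1^A(A/I_y,A/\nn)$, which we compute with the Koszul complex. For $W$ irreducible and non-trivial, $(I_y/\nn I_y\otimes W)^G$ is thus the middle homology of
$$\TT_{\det V\otimes W}(y)\to\TT_{V\otimes W}(y)\to\TT_W(y).$$
This is the cokernel of $\alpha_{M_W}$ at $y$. By \eqref{eq:DeltaE} it has dimension one if $W=W_E$ with $y\in E$, and vanishes otherwise. This proves (2).
\end{proof}

\end{document}
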